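\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ $\Box$ \\}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\PP{\mathcal{P}}
\def\NN{\mathcal{N}}
\def\EE{\mathcal{E}}
\def\Ti{\mathcal{T}}
\def\dev{\mathbf{e}}
\def\vv{\mathsf{v}}
\def\nn{\mathfrak{n}}
\def\js{\langle s\rangle}
\def\Up{\Upsilon}

\begin{document}

\title{Parabolic motions in the $N$-body problem.
Zero measure and almost full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the solutions of the Newtonian $N$-body problem in which
small clusters of bodies separate at the parabolic rate $t^{2/3}$. They
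are usually described by means of stable manifolds of invariant sets at
infinity. We prove that they have zero Lebesgue measure, for any number
of bodies, any masses and any motion inside the clusters. We also prove
that, from four bodies on, they cannot in general be described by
manifolds. If two of the masses are of order $\mu$, their Hausdorff
codimension is $O(1/|\log\mu|)$, both in the plane and in space. The
reason is that a chaotic triple can hold a distant body at the threshold
of escape for all time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A solution of the $N$-body problem is parabolic when two bodies, or two
clusters of bodies, recede from each other with relative velocity tending
to zero. In the classifications of final motions by Chazy~\cite{Cha} and
by Marchal and Saari~\cite{MS}, these solutions are the borderline between
escape and return. The known constructions of oscillatory motions, such
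as~\cite{GMPS}, are built around them.

For three bodies the classical picture is that the parabolic solutions
fill manifolds of positive codimension, see~\cite{AKN} and
\cite{McG,Eas,Rob}. Saari and Hulkower~\cite{SH,Saa84} studied the manifold
structure for $N$ bodies when all mutual distances tend to infinity. If
some bodies remain together, one is led to stable manifolds of parabolic
invariant sets at infinity, which in general have dimension larger than
one. Baldom\'a, Fontich and Mart\'{\i}n developed a theory of such
manifolds for fixed points and periodic orbits in~\cite{BFM1,BFM2}.
In~\cite{BFM3,BFM4} they extended it to tori and obtained, in the planar
problem, manifolds of parabolic solutions along which a cluster tends to a
Diophantine KAM torus.

A cluster of three or more bodies has many bounded motions which are not
quasi-periodic. Two questions therefore remain about the parabolic set as
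a whole. Is it negligible? Is it a countable union of invariant
manifolds? In this paper we show that the first answer is yes and the
second is no.

More precisely, the parabolic set has zero Lebesgue measure for every $N$
and all masses. The clusters are only required to be bounded, or to grow
slowly, and the limiting central configuration may be degenerate. On the
other hand, for $N\ge4$ and open sets of masses, the Hausdorff dimension
of the parabolic set is arbitrarily close to that of the phase space.
Consequently no stable manifold theorem can account for all parabolic
motions.

The second result comes from the following mechanism. Let a body recede
from a bounded triple, at distance $R$ and with Keplerian energy $\EE$.
To leading order, $\Up=R^3\EE$ satisfies
\[
\dot\Up=\frac2t\,\bigl(\Up-Q(t)\bigr),
\]
where $Q$ is the quadrupole moment of the triple. For a prescribed
motion of the triple there is just one bounded solution, which is why one
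expects a hypersurface. However, the instability of this equation is
polynomial in time, while that of a chaotic triple is exponential. An
exponentially small change in the initial state of the triple changes the
later averages of $Q$ by a definite amount. In this way a whole interval of
initial values of $\Up$ can be kept bounded. To get almost full dimension
we need a triple for which such corrections can be made forever while
discarding very few orbits. We use a sun, a planet and a long period comet.

Several ideas are taken from earlier work. The use of Liouville's theorem
on shrinking sets comes from the proofs that collisions are
improbable~\cite{Saa73,FK}. That invariant graphs become fractal when the
normal rates are too weak goes back to~\cite{KMY}. The return map of the
comet is a higher dimensional version of the Kepler map~\cite{Pet,CV},
and we exploit its strong twist as is done for the standard map
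in~\cite{Dua}. Slow variables are steered by the choice of a chaotic
itinerary in works on Arnold diffusion such as~\cite{GT}. Our feedback
rule is that of Blackwell's approachability theorem~\cite{Bla}. The closest
results on dimension that we know are those of Gorodetski and
Kaloshin~\cite{GK}, see also~\cite{GMP}. They concern the oscillatory
motions of restricted three-body problems, whose parabolic sets are smooth.

The paper is organized as follows. Section~\ref{sec:main} contains the
definitions and the two theorems. The measure is treated in
Section~\ref{sec:null}. In Section~\ref{sec:triple} we study the return
map of an isolated triple. In Section~\ref{sec:dim} we add the distant
bodies and estimate the dimension.

\section{Main results}\label{sec:main}

\subsection{Set up and notation}

Let $N\ge3$ and $d\ge2$. We consider
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},\qquad
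q_i\in\RR^d,\quad r_{ij}=|q_i-q_j|,\quad 0\le i\le N-1,
\end{equation}
with positive masses and center of mass at rest at the origin. The phase
space has dimension
\[
D=2d(N-1),
\]
and the flow preserves its Lebesgue measure. We put $\beta=1/(dN)\le1/6$.

We say that a solution defined for all $t\ge0$ \emph{splits into clusters}
if there is a partition of the bodies such that, as $t\to\infty$,
\begin{equation}\label{split}
\begin{aligned}
&r_{ij}=O(t^{\beta}) &&\text{if $i,j$ are in the same cluster},\\
&\liminf t^{-2/3}r_{ij}>0 &&\text{otherwise}.
\end{aligned}
\end{equation}
The center of mass $c_C$ of a cluster $C$ then has acceleration
$O(t^{-4/3})$, so that
\begin{equation}\label{limvel}
\dot c_C=v_C+O(t^{-1/3})
\end{equation}
for some vector $v_C$. Two clusters separate linearly if their limit
velocities differ, and at the rate $t^{2/3}$ if they coincide.

\begin{definition}
A solution is \emph{parabolic} if it splits into clusters and two
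different clusters have the same limit velocity. We denote by $\PP$ the
set of initial conditions of parabolic solutions.
\end{definition}

For $N=3$ this includes the parabolic, hyperbolic-parabolic and
parabolic-elliptic motions of Chazy. It also includes the solutions found
in~\cite{BFM3,BFM4}.

\subsection{The measure of the parabolic set}

\begin{theorem}\label{thm:null}
For all $N\ge3$, $d\ge2$ and all positive masses, $\PP$ has zero Lebesgue
measure. That is, for almost every initial condition, if the solution
splits into clusters then the clusters have pairwise different limit
velocities.
\end{theorem}

\begin{remark}
Apart from~\eqref{split}, nothing is assumed on the motion inside the
clusters. It may be chaotic or come arbitrarily close to collisions. The
theorem says nothing about clusters that grow faster than $t^\beta$.
\end{remark}

\subsection{The dimension of the parabolic set}

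\begin{theorem}\label{thm:dim}
There exist $\mu_0,C>0$ with the following property. Let $d\in\{2,3\}$,
$N\ge4$,
\[
m_0=1,\qquad m_1=\mu,\qquad m_2=\kappa\mu,\qquad
0<\mu<\mu_0,\quad 1/2\le\kappa\le2,
\]
and let $m_3,\dots,m_{N-1}>0$ be arbitrary. Let $\PP_*\subset\PP$ be the
set of initial conditions whose solutions exist for $t\ge0$ and satisfy:
\begin{enumerate}
\item[(1)] $r_{01},r_{02},r_{12}$ are bounded above and bounded away from zero;
\item[(2)] $t^{-2/3}r_{03}$ has a finite positive limit;
\item[(3)] $t^{-1}r_{ij}$ has a finite positive limit if $j\ge4$ and $i\ne j$.
\end{enumerate}
Then the Hausdorff dimension of $\PP_*$ satisfies
\[
\dim_H\PP_*\ge D-\frac{C}{|\log\mu|}.
\]
\end{theorem}

When $\mu$ is small this number exceeds $D-1$, which gives:

\begin{corollary}
For $d\in\{2,3\}$ and every $N\ge4$ there is a nonempty open set of masses
for which $\PP$ is not contained in any countable union of Lipschitz
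submanifolds of positive codimension.
\end{corollary}

\begin{remark}
The proof gives more. One can prescribe, anywhere in a certain open set,
the positions and velocities of the bodies $3,\dots,N-1$ and all the orbital
elements of the triple except one phase. The values of this phase which
lead to parabolic motion then contain a Cantor set of dimension at least
$1-C/|\log\mu|$. We do not know whether $\dim_H\PP=D$ for fixed masses.
\end{remark}

\section{Proof of Theorem~\ref{thm:null}}\label{sec:null}

After a rescaling, the centers of the clusters satisfy an autonomous
equation up to an exponentially small error. We treat this error as an
arbitrary forcing, and thus never differentiate the motion of the clusters.

\subsection{Preliminary facts}

The first lemma is known, see~\cite{HJ} and, for the forced equation and
its use for parabolic motions, \cite{WY}. We include the short argument.

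\begin{lemma}\label{lem:conv}
Let $W$ be analytic on an open subset of a Euclidean space. Assume that
$x(\tau)$, $\tau\ge\tau_0$, stays in a compact subset, that $x'$ is bounded
and that
\begin{equation}\label{damped}
x''+\tfrac13x'=\nabla W(x)+O(e^{-\tau}).
\end{equation}
Then $(x,x')\to(a,0)$ for some critical point $a$ of $W$.
\end{lemma}
\begin{proof}
Let $\nu=|x'|+|\nabla W(x)|+e^{-\tau}$ and
\[
H=\tfrac12|x'|^2-W(x)-\epsilon\,\nabla W(x)\cdot x'+Ce^{-2\tau}.
\]
For $\epsilon$ small and $C$ large, $H'\le-c\nu^2$ with $c>0$. As $H$ is
bounded, $\nu\in L^2$, and as $\nu$ is Lipschitz, $\nu\to0$. Hence $H$
decreases to a limit $H_\infty$, and $x$ approaches a compact set of
critical points on which $W=-H_\infty$. Near this set, \L ojasiewicz's
inequality gives $|W+H_\infty|^{1-\vartheta}\le C'|\nabla W|$ for some
$\vartheta\in(0,1/2]$. Therefore $(H-H_\infty)^{1-\vartheta}=O(\nu)$ and
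$((H-H_\infty)^\vartheta)'\le-c'\nu$ for large $\tau$. Thus $|x'|$ is
integrable.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $f$ be a $C^1$ vector field in $\RR^k$, $f(z_0)=0$, $A=Df(z_0)$,
$0<\sigma<1$ and $\epsilon>0$. Let $\gamma$ be the sum of
$\max\{\mathrm{Re}\,\lambda+\sigma,0\}$ over the eigenvalues of $A$ with
$\mathrm{Re}\,\lambda\le0$, counted with multiplicity. There is an open ball
$\mathcal B$ around $z_0$ with the following property. Given $C_0,\tau_0$,
let $\mathcal Z$ be the family of $C^1$ curves $z:[\tau_0,\infty)\to\mathcal B$
with $|z'-f(z)|\le C_0e^{-\tau}$. Then $\{z(\tau):z\in\mathcal Z\}$ has
outer measure $O(e^{(\gamma+\epsilon-k\sigma)\tau})$ as $\tau\to\infty$.
\end{lemma}
\begin{proof}
Split $\RR^k=E^u\oplus E^{cs}$ according to $\mathrm{Re}\,\lambda>0$ or
$\mathrm{Re}\,\lambda\le0$. Choose $b>0$ and an inner product making the
splitting orthogonal, with $Aw\cdot w\ge3b|w|^2$ on $E^u$ and
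$Aw\cdot w\le b|w|^2$ on $E^{cs}$. By the Jordan form, we can fix $T$ so
large that the image under $e^{TA}$ of the unit ball of $E^{cs}$ is covered
by at most $e^{(\gamma+\epsilon)T}$ balls of radius $e^{-\sigma T}/4$. Let
$0<\eta\le\min\{1,b/2\}$, to be reduced below in terms of $T$, and take
$\mathcal B$ such that $\|Df-A\|\le\eta^2$ on it.

The difference $w$ of two curves of $\mathcal Z$ satisfies
\begin{equation}\label{diff}
|w'-Aw|\le\eta^2|w|+2C_0e^{-\tau}.
\end{equation}
The function $\psi=|w_u|-\eta|w_{cs}|-4C_0e^{-\tau}$ is locally Lipschitz,
and almost everywhere
\[
\psi'\ge3b|w_u|-\eta b|w_{cs}|-2\eta^2(|w_u|+|w_{cs}|)\ge2b\psi .
\]
Since it is bounded, $\psi\le0$. If $|w(\tau)|\le e^{-\sigma\tau}$, this
and~\eqref{diff} give
\[
|w(\tau+T)-e^{TA}w_{cs}(\tau)|\le
C_T(\eta e^{-\sigma\tau}+C_0e^{-\tau})\le\tfrac14e^{-\sigma(\tau+T)},
\]
provided $\eta$ is small and $\tau$ is large. Hence a subfamily of diameter
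at most $e^{-\sigma\tau}$ at time $\tau$ is the union of at most
$e^{(\gamma+\epsilon)T}$ subfamilies of diameter at most
$e^{-\sigma(\tau+T)}$ at time $\tau+T$. By iteration, the values at time
$\tau$ are covered by $O(e^{(\gamma+\epsilon)\tau})$ sets of diameter at most
$e^{-\sigma\tau}$.
\end{proof}

\subsection{End of the proof}

We collect in a \emph{group} the clusters with the same limit velocity.
There are finitely many ways to form clusters and groups, so we fix one.
We use linear coordinates $(Y,X,z)$, with the mass metric. Here $Y$ gives
the centers of the groups, $X$ the centers of the clusters relative to
their groups, and $z$ the bodies relative to their clusters. The dimension
$n$ of the space of $X$ is positive, and that of the space of $z$ is at
most $d(N-2)$.

\emph{The centers of the groups.} Since $\ddot Y=O(t^{-2})$,
\begin{equation}\label{estY}
\dot Y=O(1),\qquad Y-t\dot Y=O(\log t).
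\end{equation}

\emph{The clusters.} By~\eqref{limvel}, the kinetic energy of the centers of
the clusters is bounded for large $t$, and the potential between different
clusters tends to zero. Hence the sum $h$ of the internal energies of the
clusters is bounded. The Lagrange--Jacobi identity reads
\[
\tfrac12\tfrac{d^2}{dt^2}|z|^2=\tfrac12|\dot z|^2+h+O(t^{\beta-4/3}).
\]
We multiply by $\chi(t/T)$, where $\chi\ge0$ is smooth, supported in $[1/2,3]$
and equal to $1$ on $[1,2]$, and integrate by parts twice. This gives
\begin{equation}\label{estz}
z=O(t^\beta),\qquad \int_T^{2T}|\dot z|^2\,dt=O(T).
\end{equation}

\emph{The centers of the clusters.} Let $U(X)$ be the Newtonian potential of
the centers, counting only pairs in the same group. Replacing clusters by
point masses produces an error $O(t^{2\beta-8/3})$ in the accelerations,
because the dipole terms vanish. The tidal effect of the other groups is
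$O(t^{2/3-3})$. Thus $\ddot X=\nabla U(X)+O(t^{-7/3})$. With
$X=t^{2/3}x(\tau)$ and $\tau=\log t$ we obtain~\eqref{damped} for
\[
W(x)=U(x)+|x|^2/9.
\]
By~\eqref{split} and~\eqref{limvel}, Lemma~\ref{lem:conv} applies, and $(x,x')$
tends to an equilibrium $(a,0)$ of the unforced equation.

We apply Lemma~\ref{lem:cover} at $(a,0)$, with $k=2n$, $\sigma=5/6$ and
$\epsilon=1/6$. The map $(x,x')\mapsto(X,\dot X)$ has Jacobian $t^{n/3}$.
So the possible values of $(X,\dot X)(t)$, along curves as in that lemma,
have measure $O(t^{\Gamma+\epsilon})$, where $\Gamma=n/3+\gamma-2n\sigma$.
Each eigenvalue $\theta$ of $D^2W(a)$ gives two eigenvalues of $A$, the
roots of $\lambda^2+\lambda/3=\theta$, and contributes to $\Gamma$ as follows.
\begin{itemize}
\item If $\theta\le0$, both real parts lie in $[-1/3,0]$ and add up to $-1/3$.
The contribution is $1/3+(2\sigma-1/3)-2\sigma=0$.
\item If $\theta>0$, one root is positive and the other is $\lambda_-<-1/3$.
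The contribution is $1/3+\max\{\lambda_-+\sigma,0\}-2\sigma<0$.
\end{itemize}
By the homogeneity of $U$ we have $D^2W(a)a=\frac23a$. For this eigenvalue
$\lambda_-=-1$, and the contribution is $-4/3$. Therefore
$\Gamma+\epsilon\le-7/6$.

\emph{Conclusion.} Countably many of the balls $\mathcal B$ cover the set of
equilibria. Given one of them and an integer $l\ge2$, let $P$ be the Borel
set of initial conditions such that, for $t,T\ge l$, we have
$(x,x')\in\mathcal B$ and \eqref{damped}, \eqref{estY}, \eqref{estz} hold with
constant $l$. It is enough to prove that $|P|=0$.

Let $P_t$ be the set of points of $P$ with $|\dot z(t)|^2\le2l$. By Liouville's
theorem and the above estimates,
\[
|P_t|=O\bigl(t^{-7/6}\,t^{\beta d(N-2)}(\log t)^{dN}\bigr)\longrightarrow0 .
\]
By~\eqref{estz}, each point of $P$ belongs to $P_t$ for at least half of the
times $t\in[T,2T]$. Hence $|P|\le\frac2T\int_T^{2T}|P_t|\,dt\to0$, and
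Theorem~\ref{thm:null} is proved.

\section{The return map of a triple}\label{sec:triple}

In this section the bodies $0,1,2$ (sun, planet and comet) are isolated,
with the masses of Theorem~\ref{thm:dim}. All estimates are uniform in
$\kappa$. We work in $\RR^3$; for $d=2$ the inclination variables are simply
omitted. The horizontal plane is identified with $\mathbb C$, we write $x_h$
for the horizontal part of $x$, and $x_h^\perp=ix_h$. Also
$\js=1+|s|$ and $\TT=\RR/2\pi\mathbb Z$.

\subsection{Preliminary facts}

Let $x=q_1-q_0$, and let $y$ be the position of the comet relative to the
center of mass of the other two bodies. Put $M_1=1+m_1$, $M_2=M_1+m_2$,
$\nu_1=m_1/M_1$ and $\nu_2=m_2M_1/M_2$. The energy is
\begin{equation}\label{energy}
h=\nu_1\Bigl(\frac{|\dot x|^2}2-\frac{M_1}{|x|}\Bigr)
+\nu_2\Bigl(\frac{|\dot y|^2}2-\frac{M_2}{|y|}\Bigr)-m_1m_2V(x,y),
\end{equation}
where
\[
V=\frac1{m_1}\Bigl(\frac1{|y+\nu_1x|}+\frac{m_1}{|y-x/M_1|}-\frac{M_1}{|y|}\Bigr).
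\]
This function is analytic in $\mu$ at $\mu=0$, where it equals
\[
V_0=\frac1{|y-x|}-\frac1{|y|}-\frac{x\cdot y}{|y|^3}.
\]
For bounded $x$ and large $y$ we have $D_x^kD_y^lV=O(|y|^{-3-l})$. The vectors
$x$ and $y$ solve Kepler problems with perturbations $\varepsilon_1\nabla_xV$
and $\varepsilon_2\nabla_yV$, where
\[
\varepsilon_1=m_1m_2/\nu_1=\kappa\mu+O(\mu^2),\qquad
\varepsilon_2=m_1m_2/\nu_2=\mu+O(\mu^2).
\]

For the planet we use Poincar\'e's variables: the mean longitude $\lambda$,
the action $L$, and $\zeta=\zeta_1+i\zeta_2$. To first order, $\zeta$ is $\sqrt L$
times the eccentricity vector. The mean motion is $\nn(L)=M_1^2/L^3$. For
the comet we use the time from perihelion $s$, the energy $E$, the longitude
of perihelion $\varpi$ and the angular momentum $G$. Its period is
$P(E)=2\pi M_2(-2E)^{-3/2}$. Together with Poincar\'e's inclination variables
these are canonical for each Kepler problem, so that
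\begin{equation}\label{elements}
\begin{gathered}
\dot L=\varepsilon_1V_\lambda,\qquad \dot\lambda=\nn-\varepsilon_1V_L,\qquad
\dot\zeta=i\varepsilon_1(V_{\zeta_1}+iV_{\zeta_2}),\\
\dot E=\varepsilon_2V_s,\qquad \dot s=1-\varepsilon_2V_E,\qquad
\dot G=\varepsilon_2V_\varpi,\qquad \dot\varpi=-\varepsilon_2V_G .
\end{gathered}
\end{equation}

We replace the inclination variables by the slopes $\rho_1,\rho_2\in\RR^2$ of
the osculating planes. Thus $y_3=\rho_2\cdot y_h$, $\dot y_3=\rho_2\cdot\dot y_h$,
and similarly for $x$. Modulo $y$ we have $\nabla_yV=\alpha x$, and modulo $x$ we
have $\nabla_xV=\alpha y$, where
\[
\alpha=\bigl(|y-x/M_1|^{-3}-|y+\nu_1x|^{-3}\bigr)/M_1=O(|y|^{-4}).
\]
Differentiating the relations which define the slopes we obtain, with
$\rho=\rho_2-\rho_1$,
\begin{equation}\label{slopes}
\dot\rho_1=\varepsilon_1\alpha\,\frac{\rho\cdot y_h}{x_h\wedge\dot x_h}\,x_h^\perp,
\qquad
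\dot\rho_2=-\varepsilon_2\alpha\,\frac{\rho\cdot x_h}{y_h\wedge\dot y_h}\,y_h^\perp .
\end{equation}

Let $\mathbf x(\lambda,L,\zeta)$ and $\mathbf y(s,E,G)$ be the planar Keplerian
positions, the second one with $\varpi=0$. We fix $G_*=1/\sqrt2$.

\begin{lemma}\label{lem:kepler}
For $G$ near $G_*$, $E\le0$ near $0$ and $|s|\le3P(E)/4$, the norm $|\mathbf y|$
is comparable to $\js^{2/3}$, and
$\partial_s^i\partial_E^j\partial_G^k\mathbf y=O(\js^{2/3+2j/3})$.
\end{lemma}
\begin{proof}
This is clear for $|s|\le1$. Otherwise, with $r=|s|^{1/3}$,
\[
\mathbf y(s,E,G)=r^2\,\mathbf y(\pm1,r^2E,G/r).
\]
The last two arguments lie in a compact set on which $P\ge4/3$ and the
eccentricity $e=(1+2EG^2/M_2^2)^{1/2}$ is near $1$. On this set
$\mathbf y(\pm1,\cdot,\cdot)$ is analytic and does not vanish, also at $G=0$. Indeed,
in Levi-Civita's variables, $\mathbf y=z^2$, $ds=|z|^2d\chi$ and $z''=Ez/2$, with
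$z(0)=G/\sqrt{M_2(1+e)}$ and $z'(0)=i\sqrt{M_2(1+e)}/2$. The claim follows by
differentiating the scaling identity.
\end{proof}

From now on $\zeta,\rho_1,\rho_2$ are measured in the frame rotated by the angle
$\varpi$. This adds $-i\dot\varpi\zeta$ and $-i\dot\varpi\rho_j$ to their equations. We
introduce the phase and the scaled elements
\[
\theta=\lambda-\varpi-\nn(L)s,\qquad
\xi=\frac{(E,\zeta,\varpi)}\mu\in\RR^4,\qquad
\eta=\frac{(L-1,G-G_*,\rho_1,\rho_2)}\mu,
\]
and write $w=(\xi,\eta)$ and $\varrho=\rho/\mu$. Then $(\theta,w)$ are local
coordinates on the aphelion section $s=-P(E)/2$.

\subsection{One revolution of the comet}

For $\mu=0$ we define
\begin{equation}\label{defS}
S(\theta,\zeta,G)=\int_{-\infty}^\infty
V_0\bigl(\mathbf x(\theta+s,1,\zeta),\mathbf y(s,0,G)\bigr)\,ds .
\end{equation}
The parabola $r=G_*^2/(1+\cos\varphi)$ crosses the unit circle at
$u_\pm=e^{\pm2\pi i/3}$. By Barker's equation
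\begin{equation}\label{barker}
s=\tfrac12G^3\bigl(\tan\tfrac\varphi2+\tfrac13\tan^3\tfrac\varphi2\bigr),
\end{equation}
it does so at the times $\pm\sqrt6/4$. Hence, for $\zeta=0$ and $G=G_*$, the
planet and the comet collide only if $\theta=\pm\theta_*$, where
$\theta_*=2\pi/3-\sqrt6/4\in(0,\pi)$. Derivatives of $S$ will always be evaluated
at $(\theta,0,G_*)$. They are analytic on $\TT_*=\TT\setminus\{\pm\theta_*\}$.
On $\TT_*$ we set
\begin{equation}\label{defFB}
\begin{aligned}
F(\theta)&=(-S_\theta,\,-\kappa S_{\zeta_2},\,\kappa S_{\zeta_1},\,-S_G),\\
B(\theta)\varrho&=S_G\,\varrho^\perp-\int_{-\infty}^\infty
\Bigl(\frac1{|\mathbf y-\mathbf x|^3}-\frac1{|\mathbf y|^3}\Bigr)
\Bigl(\frac{\varrho\cdot\mathbf x}{G_*}\,\mathbf y^\perp
+\kappa(\varrho\cdot\mathbf y)\,\mathbf x^\perp\Bigr)ds,
\end{aligned}
\end{equation}
with $\mathbf x,\mathbf y$ as in~\eqref{defS}.

\begin{proposition}\label{prop:map}
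Let $I\subset\TT_*$ be compact. There is $C_I$ such that, for $K$ large and any
$K_1$, the following holds as $\mu\to0$, uniformly on the set
\begin{equation}\label{domain}
\theta\in I,\qquad -3K\le E/\mu\le-K/2,\qquad |\zeta|/\mu+|\eta|\le K_1
\end{equation}
of the aphelion section.
\begin{enumerate}
\item[(1)] The solution returns to the section, at a point $(\bar\theta,\bar w)$. On the
way the mutual distances are bounded away from zero, $\dot s=1+o(1)$, and $w$
changes by at most $C_I$.
\item[(2)] For some analytic function $F_1$, and with errors $o(1)$ in the $C^1$
norm with respect to $(\theta,w)$,
\[
\bar\xi=\xi+F(\theta)+o(1),\qquad \bar\eta=\eta+F_1(\theta)+o(1),\qquad
\bar\theta=\theta+\nn(\bar L)P(\bar E)+o(1).
\]
\item[(3)] $\bar\varrho=\varrho+\mu\bigl(B(\theta)+o(1)\bigr)\varrho$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\theta$ be near $I$, let $\mu$, $E$, $\zeta$ and $\mu\eta$ be small, and let
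$|s|\le3P(E)/4$. In this region the bodies are separated, by continuity for
bounded $s$ and by Lemma~\ref{lem:kepler} for large $|s|$. The same lemma shows
that $V$ and the coefficients in~\eqref{slopes}, divided by $\mu$, are
$O(\js^{-2})$. A derivative with respect to $E$ costs a factor $\js^{2/3}$. One
with respect to $L$ at fixed $\theta$ costs a factor $\js$. The other
derivatives cost nothing. Moreover, by~\eqref{elements},
\[
\dot\theta=-\varepsilon_1V_L+\varepsilon_2V_G+\varepsilon_2\nn V_E
-\varepsilon_1\nn'\,s\,V_\lambda .
\]
We take $s$ as independent variable and write $d\theta/ds=\mu\Theta$ and $dw/ds=W$.
A derivative with respect to $w$ carries a factor $\mu$. Therefore
\begin{equation}\label{bounds}
\begin{aligned}
|W|+|D_\theta W|&\le C\js^{-2},&\qquad |D_wW|&\le C\mu\js^{-1},\\
|\Theta|+|D_\theta\Theta|&\le C\js^{-1},& |D_w\Theta|&\le C\mu,
\end{aligned}
\end{equation}
with $C$ depending only on $I$.

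We integrate over an interval of length $O(\mu^{-3/2})$. On it $w$ changes by at most
some $C_I$, and $\theta$ by $O(\mu|\log\mu|)$. For $K$ large, $P(E)$ changes by less
than ten percent. So the solution stays in the region until it reaches
$s=P(E)/2$. It does so transversally, since there $dP(E)/ds=O(\mu^{3/2})$. This
proves (1).

In the variational equations, $D_\theta W$ has bounded integral. The integrals of
$|D_wW|$, $\mu|D_\theta\Theta|$ and $\mu|D_w\Theta|$ are $O(\mu^{1/2})$. By Gronwall's lemma
and dominated convergence, the map between the two values of $s$ converges in $C^1$
to $(\theta,w)\mapsto(\theta,w+\int_\RR W_0\,ds)$. Here $W_0$ is the value of $W$ at
$\mu=0$, $E=0$, $\zeta=0$, $L=1$, $G=G_*$, $\rho_j=0$. The endpoints depend on
$(\theta,w)$, with derivatives $O(\mu^{-3/2})$. Their contribution is $o(1)$, because
$(\mu\Theta,W)=O(\mu^{5/2})$ there.

Along the unperturbed motion $dV/ds=V_\lambda+V_s$, so that
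$\int V_s\,ds=-S_\theta$. With~\eqref{elements}, this identifies the $\xi$-component of
$\int W_0\,ds$ as $F$. At the new aphelion we replace $s=P/2$ by $s=-P/2$, which
adds $\nn P$ to $\theta$. This proves (2).

Finally, by~\eqref{slopes}, $\varrho$ solves a homogeneous linear equation whose matrix
is $O(\mu\js^{-2})$. By dominated convergence, the integral of this matrix is
$\mu(B(\theta)+o(1))$. This proves (3).
\end{proof}

\subsection{Properties of $F$ and $B$}

We do not need to compute these functions. Their singularities suffice.

\begin{lemma}\label{lem:sing}
Let $0\ne\vv=(\vv_\theta,\vv_1,\vv_2,\vv_G)$ and
$g=\vv_\theta S_\theta+\vv_1S_{\zeta_1}+\vv_2S_{\zeta_2}+\vv_GS_G$.
\begin{enumerate}
\item[(1)] The function $g$ is unbounded on $\TT_*$.
\item[(2)] If $\vv_G=0$, then $g$ takes negative values.
\item[(3)] As $\theta\to\pm\theta_*$ we have $F=O(|\theta\mp\theta_*|^{-1})$, and
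$(\theta\mp\theta_*)^2B(\theta)$ tends to a positive multiple of $B_\pm$, where
$B_\pm\varrho=-(\varrho\cdot u_\pm)u_\pm^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=(\theta,\zeta,G)$ be near $p_*=(\theta_*,0,G_*)$. Let $b(p)$ be the signed
distance from the origin to the planar curve $s\mapsto\mathbf y-\mathbf x$, near the
time of collision. It is analytic, and $b_\theta\ne0$ because the circle and the
parabola are transversal. By Morse's lemma with parameters there is a new
time $\sigma$ such that $|\mathbf y-\mathbf x|^2=\sigma^2+b^2$. Up to a smooth function,
$S$ equals
\[
\int_{-\sigma_0}^{\sigma_0}\frac{\phi(\sigma,p)\,d\sigma}{\sqrt{\sigma^2+b^2}},
\qquad \phi=\frac{ds}{d\sigma}=\phi_0(p)+\phi_1(p)\sigma+\sigma^2\phi_2(\sigma,p).
\]
The term in $\phi_1$ cancels and the term in $\phi_2$ has bounded gradient. Hence
\begin{equation}\label{logS}
S=-2\phi_0(p)\log|b(p)|+S_1(p),\qquad \nabla S_1=O(1).
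\end{equation}
The collision surface $b=0$ is a graph $\theta=\vartheta(\zeta,G)$. On it
$\phi_0=\mathcal W^{-1/2}$, where $\mathcal W(\zeta,G)$ is the square of the relative
speed at collision.

The same change of time in~\eqref{defFB} gives an integral which is asymptotic
to $2\phi_0b^{-2}(G_*^{-1}+\kappa)B_+$. Together with~\eqref{logS}, this proves (3)
at $\theta_*$, and the case of $-\theta_*$ is the same. Formula~\eqref{logS} also shows
the following. If $\vv$ is not tangent to the collision surface at $p_*$, then $g$
is unbounded above and below near $\theta_*$. If it is tangent, then $g$ is bounded
near $\theta_*$ only if $d\mathcal W(\vv)=0$.

We compute $d\vartheta$ and $d\mathcal W$, writing $G=G_*$, so that $1/G=2G$. Let
\[
a_1=-\tfrac12\zeta_1+\tfrac{\sqrt3}2\zeta_2,\qquad
a_2=\tfrac{\sqrt3}2\zeta_1+\tfrac12\zeta_2 .
\]
Near $u_+$ and to first order in $\zeta$, the planet has radius $1-a_1$, polar angle
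$\theta+s+2a_2$, radial velocity $a_2$ and angular momentum $1$. For the comet, the
equation of the parabola and~\eqref{barker} give
\[
\delta r=4G\,\delta G+\sqrt3\,\delta\varphi,\qquad
\delta s=\tfrac{3\sqrt3}2\delta G+2G\,\delta\varphi,
\]
and its radial velocity at $u_+$ is $\sqrt3\,G$. A collision requires
$\delta r=-a_1$ and $\delta\varphi=\delta\vartheta+\delta s+2a_2$. The squared speeds are
$2/r$ and $2/r-1$. From these relations,
\begin{align*}
\tfrac{\sqrt3}2\,\delta\vartheta&=(G-\tfrac12)a_1-\sqrt3\,a_2-(2G+\tfrac14)\,\delta G,\\
\delta\mathcal W&=4(1-G)a_1-2\sqrt3\,G\,a_2-2\,\delta G .
\end{align*}
In particular $\frac{\sqrt3}2\vartheta_{\zeta_1}=-(\frac G2+\frac54)$ and
$\mathcal W_{\zeta_1}=-(2+G)$. Consequently the three numbers
\begin{equation}\label{nonzero}
\vartheta_{\zeta_1},\qquad
\mathcal W_{\zeta_2}=\sqrt3\,(2-3G),\qquad
\tfrac{\sqrt3}2(\vartheta_{\zeta_1}\mathcal W_G-\vartheta_G\mathcal W_{\zeta_1})=1-\tfrac{13}4G
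\end{equation}
are different from zero.

By reflection and time reversal, $S(-\theta,\zeta_1,-\zeta_2,G)=S(\theta,\zeta_1,\zeta_2,G)$.
So the even part of $g$ corresponds to the vector $(0,\vv_1,0,\vv_G)$ and the odd
part to $(\vv_\theta,0,\vv_2,0)$. If $g$ is bounded, both vectors are tangent to the
collision surface and annihilate $d\mathcal W$. By~\eqref{nonzero} both vanish, and this
proves (1).

If $\vv_G=0$ and $g\ge0$, the even part $\vv_1S_{\zeta_1}$ is nonnegative. Since
$\vartheta_{\zeta_1}\ne0$, this forces $\vv_1=0$. Then $g$ is odd and nonnegative, hence
zero, which contradicts (1). This proves (2).
\end{proof}

\begin{lemma}\label{lem:norm}
There is a smooth positive function $\NN$ on $\RR^2\setminus\{0\}$, homogeneous of
degree one, such that $\min_\pm\nabla\NN(\varrho)\cdot B_\pm\varrho<0$ for all $\varrho\ne0$.
\end{lemma}
\begin{proof}
Write $\varrho=re^{i\gamma}$ and $\gamma_\pm=\gamma\mp2\pi/3$. We try
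$\NN=re^{-\chi(\gamma)}$. Then
\[
\nabla\log\NN\cdot B_\pm\varrho=-\sin\gamma_\pm\cos\gamma_\pm+\chi'\cos^2\gamma_\pm .
\]
It is enough to have $\chi'<m$, where $m(\gamma)$ is the largest of those numbers
$\tan\gamma_\pm$ which are defined. The two tangents have no common pole. Hence $m$ is
lower semicontinuous and bounded below, and its integral over $\TT$ is $+\infty$.
Thus some smooth function below $m$ has positive mean. Subtracting the mean, we
obtain $\chi'$.
\end{proof}

We set $\NN(0)=0$, and $f(\theta,\varrho)=\nabla\log\NN(\varrho)\cdot B(\theta)\varrho$ for
$\varrho\ne0$. This function is homogeneous of degree zero in $\varrho$.

\begin{proposition}\label{prop:control}
There are $\delta>0$, a vector $\Omega=(0,0,0,\omega)$ with $\omega\ne0$, and closed intervals
$I_1,\dots,I_k\subset\TT_*$, of lengths in $(0,\pi)$ and on which $S_{\theta\theta}\ne0$, with the
following property. For every $\kappa$, every $\varrho\ne0$ and every
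$\dev\in\RR^4\times[0,\infty)$ there is $j$ such that
\begin{equation}\label{control}
\dev\cdot\bigl(F(\theta)-\Omega,\,f(\theta,\varrho)\bigr)\le-\delta|\dev|
\qquad\text{for all }\theta\in I_j .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the convex hull of $F(\TT_*)$. By (1) of Lemma~\ref{lem:sing} it lies
in no hyperplane, so it has interior points. By (2), the origin is interior to
its projection on the first three coordinates. The interior of this projection is
the projection of the interior of $\mathcal C$. Hence the interior of $\mathcal C$ meets the
last axis in a nonempty open interval, where we choose $\Omega\ne0$. Since $\kappa$ only
rescales the two middle coordinates, one $\Omega$ serves for all $\kappa$.

Fix $\kappa$ and unit vectors $\dev,\varrho$. The left hand side of~\eqref{control} is negative
for some $\theta$. If $\dev_5=0$, this holds because $\Omega$ is interior to $\mathcal C$. If
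$\dev_5>0$, we choose a sign by Lemma~\ref{lem:norm} and let $\theta\to\pm\theta_*$. By (3) of
Lemma~\ref{lem:sing} the expression tends to $-\infty$.

The analytic function $S_\theta$ is unbounded on both components of $\TT_*$, so the zeros
of $S_{\theta\theta}$ are isolated and we can avoid them. The strict inequality persists on
an interval around $\theta$ and for nearby $(\kappa,\dev,\varrho)$. We conclude by compactness
and homogeneity.
\end{proof}

\section{Proof of Theorem~\ref{thm:dim}}\label{sec:dim}

We use Proposition~\ref{prop:map} with $I=\bigcup I_j$. The remaining parameters
are chosen in this order: $K$ and $K_1$ large, $\mu$ small, a speed $v$ large and an
initial time $t_0$ large. Only $v$ and $t_0$ depend on $N$ and on
$m_3,\dots,m_{N-1}$. As before, $o(1)$ refers to $\mu\to0$. We write $o_*(1)$ for
quantities which tend to zero as $t_0\to\infty$, uniformly for $t\ge t_0$, when the other
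parameters are fixed.

\subsection{The distant bodies}

Let $Z$ be the position of body $3$ relative to the center of mass of the triple,
and $R=|Z|$. For $j\ge4$ let $Y_j$ be the position of body $j$ relative to the center
of mass of the first four. We write $X=(Z,Y_j,\dot Z,\dot Y_j)$, $M=M_2+m_3$ and
$c=(9M/2)^{1/3}$. We define
\begin{gather*}
\EE=\frac{|\dot Z|^2}2-\frac MR,\qquad
\Ti=\sum_{j\ge4}m_jD^2\Bigl(\frac1{|\cdot|}\Bigr)(Y_j),\qquad
\Phi=\tfrac12Z\cdot\Ti Z,\\
\Up=R^3\bigl(\EE+\tfrac45\Phi\bigr),\qquad
Q=\frac M{M_2}\bigl(\nu_1\Pi(x)+\nu_2\Pi(y)\bigr),\qquad
Q_0=\frac{5M\kappa}{32\mu K^2},
\end{gather*}
where $\Pi(y)=\frac12\bigl(3(y\cdot Z/R)^2-|y|^2\bigr)$. If $N=4$, then $\Ti$ and $\Phi$
vanish and $v$ plays no role.

Fix distinct unit vectors $a_j$, $j\ge4$, and let $e_1$ be the first horizontal unit
vector. Let $\mathcal O$ be the nonempty open set of $X$ given by
\begin{gather*}
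|\dot Y_j-va_j|<1,\qquad |Y_j-t_0\dot Y_j|<1,\qquad |Z-ct_0^{2/3}e_1|<1,\\
Z\cdot\dot Z>0,\qquad |Z\wedge\dot Z|<1,\qquad |\Up-Q_0/2|<Q_0/10 .
\end{gather*}

\begin{lemma}\label{lem:outer}
Let $X(t_0)\in\mathcal O$. As long as the triple has diameter at most $1/\mu$ and
$|\Up|\le Q_0$, we have
\begin{gather*}
|\dot Y_j-va_j|\le2,\qquad Y_j=t\dot Y_j+O(\log t),\\
R=ct^{2/3}\bigl(1+O(t^{-2/3})\bigr),\qquad Z/R=e_1+o_*(1),
\end{gather*}
and
\begin{equation}\label{Upsilon}
\dot\Up=\frac2t\bigl(\Up-Q+r(t)\bigr),\qquad |r(t)|\le Q_0/20 .
\end{equation}
\end{lemma}
\begin{proof}
The constants below may depend on $\mu$. They may also depend on $v$, except in the
terms where $v$ is displayed. We argue by continuity, assuming
\[
|\dot Y_j-va_j|\le2,\quad |Y_j-t\dot Y_j|\le t,\quad |Z\wedge\dot Z|\le2,\quad
\dot R\ge0,\quad \tfrac12\le \frac R{ct^{2/3}}\le2 .
\]
For $v$ large, each body $j\ge4$ is then at distance at least a constant times $vt$
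from all the others. Hence $\ddot Y_j=O(t^{-2})$, which gives the estimates for $Y_j$
with strict inequalities. It follows that
\[
\Ti=O(v^{-3}t^{-3}),\qquad \dot\Ti=-3\Ti/t+O(t^{-5}\log t),\qquad \EE=O(t^{-5/3}).
\]
The multipole expansion gives
\begin{equation}\label{eqZ}
\ddot Z=\nabla_Z\Bigl(\frac MR+\frac Q{R^3}\Bigr)+O(R^{-5})+\Ti Z+O(v^{-4}t^{-4}R^2).
\end{equation}
So the derivative of $Z\wedge\dot Z$ is $O(t^{-5/3})$, and $Z\wedge\dot Z$ changes by $o_*(1)$.
The same is true of $Z/R$, whose derivative is $O(R^{-2})$. Next,
\[
\dot R^2=\frac{2M}R+2\EE-\frac{|Z\wedge\dot Z|^2}{R^2}=\frac{2M}R\bigl(1+O(t^{-2/3})\bigr).
\]
Thus $\dot R>0$ and $R^{3/2}=c^{3/2}t+O(t^{1/3})$. This closes the continuity argument.
It also gives $\dot R/R=\frac2{3t}(1+O(t^{-2/3}))$ and, for $t_0$ large,
$|\dot Z-\frac2{3t}Z|\le3/R$.

Using these relations and~\eqref{eqZ},
\begin{align*}
\dot\EE&=-\frac{2Q}{tR^3}+\frac{4\Phi}{3t}+\bigl(O(v^{-3})+o_*(1)\bigr)t^{-3},\\
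\dot\Phi&=\frac{4\Phi}{3t}-\frac{3\Phi}t+\bigl(O(v^{-3})+o_*(1)\bigr)t^{-3}.
\end{align*}
The terms in $\Phi$ cancel in $\dot\EE+\frac45\dot\Phi$. We obtain~\eqref{Upsilon} with
$r=O(v^{-3})+o_*(1)$.
\end{proof}

In the situation of Lemma~\ref{lem:outer}, the distant bodies perturb the equations for
$x$ and $y$ by terms which are $O(t^{-2})$, together with their first derivatives. The
accelerations $\ddot Z,\ddot Y_j$ and their first derivatives are $o_*(1)$. For fixed $\mu$,
the return times in Proposition~\ref{prop:map} are bounded by some $T_\mu$ and have
bounded derivatives. Therefore the return map of the full system differs, by $o_*(1)$ in
the $C^1$ norm, from the map in which the triple is isolated and $X$ moves freely. In
particular, (1) and (2) of Proposition~\ref{prop:map} remain true, with errors that are also
$C^1$ small with respect to $X$. Item (3) holds with an additional error $o_*(1)$.

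We measure variations of $X$ with the norm
\[
\|\delta X\|=\epsilon_0\bigl(|(\delta Z,\delta Y_j)|+T_\mu|(\delta\dot Z,\delta\dot Y_j)|\bigr).
\]
We choose $\epsilon_0$ small in terms of $\mu$ and $v$, before $t_0$. Then the return map
satisfies
\begin{equation}\label{dX}
\|\delta\bar X\|\le3\|\delta X\|+|\delta\theta|+|\delta w| .
\end{equation}

\subsection{Arcs and their images}

An \emph{arc} is a $C^1$ curve $\theta\mapsto(\theta,w(\theta),X(\theta))$ in the aphelion section,
defined on an interval of length $4\pi$, with
\[
|dw/d\theta|+\|dX/d\theta\|\le\mu^{5/4}.
\]
Let $\Lambda=\mu^{-3/2}$.

\begin{lemma}\label{lem:arcs}
There are $c_1,C_1>0$, independent of $\mu$, with the following property. Consider the
part of an arc above a lift of some $I_j$. Assume that it satisfies~\eqref{domain} and
that Lemma~\ref{lem:outer} applies during the next revolution. Then, on this part,
\begin{equation}\label{expansion}
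c_1\Lambda\le|d\bar\theta/d\theta|\le C_1\Lambda ,
\end{equation}
and its image contains $p=\lfloor c_1\Lambda\rfloor$ arcs whose intervals of definition are at
mutual distance at least $1$.
\end{lemma}
\begin{proof}
By (2) of Proposition~\ref{prop:map} and~\eqref{dX}, the derivatives of $\bar w$ and $\bar X$
along the arc are bounded independently of $\mu$. Moreover
$d\bar\xi_1/d\theta=-S_{\theta\theta}+o(1)$ is bounded away from zero, and $d\bar L/d\theta=O(\mu)$.
Since
\[
\nn(\bar L)P(\bar E)=2\pi M_2\,\nn(\bar L)\,(-2\bar\xi_1)^{-3/2}\Lambda,
\]
we obtain~\eqref{expansion}. The image is thus a graph of slope $O(\mu^{3/2})$ over an interval
of length comparable to $\Lambda$. The last claim follows after reducing $c_1$.
\end{proof}

\subsection{The induction procedure}

Fix $X\in\mathcal O$ and any $w$ in a small ball around $((-K,0,0,0),0)$, on which
$\NN(\varrho)<1$. The arc of generation $0$ is the one with these constant values, at time
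$t_0$. For each arc of generation $n$ we will select an interval $I_j$, and
Lemma~\ref{lem:arcs} will provide $p$ arcs of generation $n+1$.

Each arc of generation $n$ carries a reference value
\[
\xi^*=(-K^*,0,0,n\omega),\qquad K\le K^*\le2K,
\]
with $K^*=K$ for $n=0$. We define the deviation
\[
\dev=(\xi-\xi^*,\ell),\qquad \ell=\mu^{-1}\log\max\{1,\NN(\varrho)\}.
\]
Along an arc, $\xi$ and $\varrho$ vary by $O(\mu^{5/4})$, so $\dev$ varies by $o(1)$. We mark one
point on every arc. The generations are grouped in \emph{blocks} of
$n_0=\lceil2\pi/(\mu|\omega|)\rceil$. The two rules are the following.
\begin{enumerate}
\item[R1] On each arc we select the interval $I_j$ given by Proposition~\ref{prop:control} for
the values of $\dev$ and $\varrho$ at the marked point. If $\varrho=0$ there, we use any nonzero
vector in its place.
\item[R2] If $n$ is a multiple of $n_0$, we set $K'=K$ when $\Up\ge Q_0/2$ at the marked
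point, and $K'=2K$ otherwise. For the descendants in this block, $K^*$ moves towards $K'$
by $\delta/4$ per generation, the last step being possibly shorter, and then stays there.
\end{enumerate}

\begin{proposition}\label{prop:induction}
There is $r_0$, independent of $K$ and $\mu$, such that all generations are defined and at
every point of every arc of generation $n$:
\begin{enumerate}
\item[$(a)_n$] $|\dev|\le r_0$;
\item[$(b)_n$] $|\zeta|/\mu+|\eta|\le K_1$;
\item[$(c)_n$] $|\Up-Q_0/2|\le Q_0/10$, if $n$ is a multiple of $n_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The claims hold for $n=0$. Assume that they hold up to generation $n$. For $K$ large in
terms of $r_0$, $(a)_n$ and $(b)_n$ imply~\eqref{domain} on the selected part of each arc, and
the diameter of the triple stays below $1/\mu$. A block lasts at most $n_0T_\mu$, so
by~\eqref{Upsilon} $\Up$ changes by $o_*(1)$ during it. By continuity, Lemma~\ref{lem:outer}
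applies throughout the next revolution, and generation $n+1$ is defined.

\emph{Item $(a)$.} By Proposition~\ref{prop:map} and R2,
\[
|(\bar\xi-\bar\xi^*)-(\xi-\xi^*)-(F(\theta)-\Omega)|\le\delta/4+o(1).
\]
If $\ell>0$, then $\bar\ell=\max\{0,\ell+f(\theta,\varrho)+o(1)\}$. In this case the direction of
$\varrho$ differs by $o(1)$ from its direction at the marked point. If $\ell=0$, then $\bar\ell$ is
bounded by a constant. We expand $|\bar\dev|^2$ and use R1 and~\eqref{control}. This gives
\[
|\bar\dev|^2\le|\dev|^2-\delta|\dev|+C_0,
\]
where $C_0\ge1$ depends only on $\delta$, $\Omega$ and the bounds of $F$ and $f$ on $I$. Hence
$(a)_{n+1}$ holds with $r_0^2=(C_0/\delta)^2+C_0$.

\emph{Item $(b)$.} The energy $h$ and the angular momentum $J$ of the triple have
derivatives $O(t^{-2})$. Their total change is therefore less than $\mu^2$ if $t_0$ is large. So
\[
h/\mu=-\tfrac12+O(\mu),\qquad J/\mu=(0,0,1+\kappa G_*)+O(\mu).
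\]
By $(a)_{n+1}$, the variables $E$, $\zeta$ and $\rho_2-\rho_1$ are $O(\mu)$. All these constants
depend on $K$ and $r_0$, but not on $K_1$ or $n$. From~\eqref{energy} we get $L=1+O(\mu)$. Now
\[
J=\nu_1\,(x_h\wedge\dot x_h)\,(-\rho_1,1)+\nu_2\,(y_h\wedge\dot y_h)\,(-\rho_2,1).
\]
By $(b)_n$ and (1) of Proposition~\ref{prop:map}, the two wedge products differ from $L$ and
$G$ by $o(\mu)$. The vertical component gives $G=G_*+O(\mu)$, and the horizontal one gives
$\rho_1,\rho_2=O(\mu)$. This is $(b)_{n+1}$, for a suitable $K_1$.

\emph{Item $(c)$.} Assume that a block ends at generation $n+1$. We first compute the time
average $\langle Q\rangle$ over this block. Except in $O(K/\delta)=o(n_0)$ revolutions, $K^*=K'$.
During each of the others, $|E/\mu+K'|\le r_0+C_I$. The inclination of the comet is $O(\mu)$,
and $\varpi=\mu l\omega+O(\mu)$ in the revolution number $l$. Put $a=1/(2\mu K')$. By
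Lemma~\ref{lem:kepler} and the scaling used in its proof, the comet is close to a rectilinear
ellipse:
\[
y=-a\bigl(e^{i\varpi}(1-\cos u)+O(1/K)+o(1)\bigr),\qquad s=a^{3/2}(u-\sin u).
\]
The revolution lasts $2\pi a^{3/2}(1+O(1/K)+o(1))$. Since
$\frac1{2\pi}\int_0^{2\pi}(1-\cos u)^3du=\frac52$ and $Z/R=e_1+o_*(1)$, the average of $Q$ over
it is
\[
M\kappa\mu a^2\Bigl(\frac52\cdot\frac{1+3\cos2\varpi}4+O(1/K)+o(1)\Bigr).
\]
In a block $\varpi$ makes one turn, in almost equal steps. Thus
\[
\langle Q\rangle=Q_0\,(K/K')^2\bigl(1+O(1/K)+o(1)\bigr).
\]
We fix $K$ so large that $\langle Q\rangle\ge0.9\,Q_0$ if $K'=K$, and $\langle Q\rangle\le0.3\,Q_0$ if
$K'=2K$. During a block, $t$ changes by a factor $1+o_*(1)$, and at its start
$0.4\,Q_0\le\Up\le0.6\,Q_0$. By~\eqref{Upsilon}, the total change of $\Up$ in the block is
negative if $K'=K$ and positive if $K'=2K$. In both cases it is $o_*(1)$.

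By R2, it only remains to check that $\Up$ varies by $o_*(1)$ along the arc at which the block
starts. Let $n_1$ be its generation and $\tau=t_0+n_1$. Its points are reached at times
comparable to $\tau$. Let $l=\max\{0,n_1-\lceil3\log_2\tau\rceil\}$ and consider the preimage of the
arc in generation $l$. If $l=0$, then $\Up$ is constant on it. Otherwise, by~\eqref{expansion}
and $c_1\Lambda\ge2$, it has length $O(\tau^{-3})$. Since $D_X\Up=O(\tau^2)$, the function $\Up$ varies
on it by $O(1/\tau)$. In the remaining $O(\log\tau)$ revolutions, $\Up$ changes by
$O(\tau^{-1}\log\tau)$ along each orbit. This proves $(c)_{n+1}$.
\end{proof}

\subsection{End of the proof}

The preimages in generation $0$ of the arcs of generation $n$ are $p^n$ closed intervals of
phases, all contained in a lift of one $I_j$. By Lemma~\ref{lem:arcs} they are at mutual
distance at least $(C_1\Lambda)^{-n}$. Let $\mathcal K$ be the Cantor set of phases which belong to
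one of these intervals for every $n$.

For $\theta\in\mathcal K$ the solution exists for all $t\ge t_0$. By Propositions~\ref{prop:map}
and~\ref{prop:induction} it satisfies (1) of Theorem~\ref{thm:dim}. By Lemma~\ref{lem:outer} and
$\ddot Y_j=O(t^{-2})$ it satisfies (2) and (3). Hence its forward orbit lies in $\PP_*$.

Give mass $p^{-n}$ to each interval of generation $n$, and let
\[
\varsigma=\frac{\log p}{\log(C_1\Lambda)}\ge1-\frac C{|\log\mu|}.
\]
A set of diameter $\epsilon\in[(C_1\Lambda)^{-n-1},(C_1\Lambda)^{-n})$ meets at most one of these
intervals. Its mass is thus at most $p^{-n}\le p\,\epsilon^\varsigma$. Therefore the Hausdorff measure
of $\mathcal K$ satisfies $\mathcal H^\varsigma(\mathcal K)\ge1/p$.

This holds for all $(w,X)$ in an open set. Together with $\theta$ and the time $t'>0$ elapsed from
the section, these variables are coordinates on a flow box. We use Eilenberg's
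inequality~\cite[2.10.25]{Fed}: for a Lipschitz map $\pi$ into $\RR^{D-1}$ and any set $A$,
\[
\int^*\mathcal H^\varsigma(A\cap\pi^{-1}(b))\,db\le C_\pi\,\mathcal H^{D-1+\varsigma}(A).
\]
We apply it to $A=\PP_*$, intersected with the flow box, and $\pi=(w,X,t')$. The left hand side
is positive. Hence $\dim_H\PP_*\ge D-1+\varsigma$, and Theorem~\ref{thm:dim} is proved.

\end{document}
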